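# Ball quotients of critical exponent less than two are Stein

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Dey and Kapovich that $\mathbb B^n/\Gamma$ is Stein for every discrete torsion-free group $\Gamma<\mathrm{PU}(n,1)$ of critical exponent less than $2$. If only the critical exponent at infinity is less than $2$, we show that the quotient is holomorphically convex. We also prove sharp analogues for $q$-completeness.

## 1. Introduction

Let $X=\mathbb B^n$ carry the complex hyperbolic metric of holomorphic sectional curvature $-4$. Throughout, $\Gamma<\mathrm{PU}(n,1)$ is discrete and torsion-free, and $M=X/\Gamma$. We do not assume that $\Gamma$ is finitely generated. For $S\subset\Gamma$ put
$$\delta(S)=\inf\Big\{s\ge0:\sum_{\gamma\in S}e^{-s\,d(o,\gamma o)}<\infty\Big\}.$$
This number does not depend on $o\in X$.

### Previous results

Dey and Kapovich [DK] proved that $M$ is Stein if $\Gamma$ is convex-cocompact and $\delta(\Gamma)<2$. They conjectured that convex-cocompactness can be dropped.

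The best previous results known to us are due to Sarem [S], who builds on work of Chen [C] and Miebach [Mi]. He proved the following.

- The conjecture holds for geometrically finite groups, for parabolic groups, and for groups whose Patterson–Sullivan masses grow subexponentially.
- A geometrically finite quotient is holomorphically convex if and only if the quotients by its parabolic subgroups are Stein.
- If $\delta(\Gamma)=2$ and $M$ contains a compact subvariety of positive dimension, then $\Gamma$ is *complex Fuchsian*: it acts cocompactly on a complex geodesic.

For larger exponents, Connell, McReynolds and Wang [CMW] proved that $M$ has no compact $q$-dimensional subvariety when $\delta(\Gamma)<2q$.

### New results

We prove the conjecture in full.

**Theorem A.** *If $\delta(\Gamma)<2$, then $M$ is Stein.*

Holomorphic convexity needs only a hypothesis at infinity. For a nonempty compact $K\subset X$, let $\Gamma_K$ be the set of $\gamma\in\Gamma$ for which some geodesic segment from $K$ to $\gamma K$ meets $\Gamma K$ only inside $K\cup\gamma K$. The *critical exponent at infinity*, or entropy at infinity [ST, CDST], is
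$$\delta_\infty(\Gamma)=\inf_K\delta(\Gamma_K)\le\delta(\Gamma).$$

**Theorem B.** *If $\delta_\infty(\Gamma)<2$, then $M$ has a smooth exhaustion function that is strictly plurisubharmonic outside a compact set. In particular, $M$ is holomorphically convex.*

Both theorems follow from the case $q=1$ of Theorem C below. A complex $n$-manifold is *$q$-convex* if it has a smooth exhaustion whose Levi form has at least $n-q+1$ positive eigenvalues outside a compact set. It is *$q$-complete* if that compact set can be taken empty.

A discrete parabolic group $H$ acts by Euclidean isometries on the space $\mathbb C^{n-1}$ of complex geodesics ending at its fixed point. Its orbits there lie at finite Hausdorff distance from a unique real linear subspace $V$ (Lemma 5.1). Put
$$\kappa(H)=\dim_{\mathbb C}(V\cap iV).$$

**Theorem C.** *Let $1\le q\le n$, and consider the condition*
$$(\mathrm P_q)\qquad \kappa(H)<q\ \text{ for every parabolic subgroup }H<\Gamma.$$

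1. *If $\delta_\infty(\Gamma)<2q$, then $M$ is $q$-convex if and only if $(\mathrm P_q)$ holds.*
2. *If $\delta(\Gamma)<2q$, then $M$ is $q$-complete if and only if $(\mathrm P_q)$ holds.*
3. *If $\delta_\infty(\Gamma)<q+1$, then $(\mathrm P_q)$ holds.*

*In particular, $M$ is $q$-complete whenever $\delta(\Gamma)<q+1$.*

The constants in Theorems A, B, C(2) and C(3) are sharp. Section 7 gives the examples and some further consequences.

### Method

For $\delta(\Gamma)<s<2$, the reciprocal of the Poincaré series $u_s(x)=\sum_\gamma\cosh^{-s}d(x,\gamma o)$ is strictly plurisubharmonic. It need not be an exhaustion, because $u_s$ can be unbounded.

The main new step is Proposition 4.3: *every component of a sufficiently high superlevel set of $u_s$ has elementary stabilizer.* We can therefore glue in exhaustion functions of elementary quotients along these components.

Several tools are adapted from earlier work. The Levi form estimate for $u_s$ is a variant of those in [DK, CMW, S]. The gradient flow of $\log u_s$ is a version of the natural flow of [CMW]. Gluing in functions from cusps follows [C, S]. The idea of penalizing visits to a compact set, which we use to pass from $\delta$ to $\delta_\infty$, comes from the theory of pressure at infinity [GNST].

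## 2. Preliminaries

**The ball.** See [Go] for the standard formulas. Write $\langle x,y\rangle=\sum x_j\bar y_j$ and
$$c(x,y)=\cosh d(x,y)=\frac{|1-\langle x,y\rangle|}{\sqrt{(1-|x|^2)(1-|y|^2)}},\qquad P(x,y)=\frac{1-|x|^2}{|1-\langle x,y\rangle|^2}.$$
The function $P$ is smooth and positive on $X\times\overline X$. The metric on $T_0X=\mathbb C^n$ is the Euclidean one. To *recentre at $x$* means to transport all objects by an automorphism sending $x$ to $0$.

Define the invariant ratio
$$r_p(x,y)=\frac{c(x,y)}{c(p,x)\,c(p,y)}.$$
Since $r_0(x,y)=|1-\langle x,y\rangle|$, we always have $r_p\le2$. If $\Delta=d(p,x)+d(p,y)-d(x,y)$, then $\frac12e^{-\Delta}\le r_p(x,y)\le4e^{-\Delta}$. Gromov hyperbolicity and volume comparison, respectively, give the following two facts.

**(G1)** If $r_p(x,y)\ge\theta>0$, then $d(p,[x,y])\le R(\theta)$ for a constant $R(\theta)$. Conversely, if $d(p,[x,y])\le R$, then $r_p(x,y)\ge\frac12e^{-2R}$.

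**(G2)** An $\varepsilon$-separated set has at most $C(\varepsilon,R)(1+\ell)$ points within distance $R$ of a segment of length $\ell$.

**Levi forms.** Write $Lf(\zeta)=\sum f_{j\bar k}\zeta_j\bar\zeta_k$. Let $\operatorname{tr}_qf$ be the sum of the $q$ smallest eigenvalues of $Lf$ with respect to the metric. Equivalently, it is the least trace of $Lf$ on a complex $q$-plane. It is a continuous function, and
$$\operatorname{tr}_q(f+g)\ge\operatorname{tr}_qf+\operatorname{tr}_qg,\qquad \operatorname{tr}_q(\lambda\circ f)\ge\lambda'(f)\operatorname{tr}_qf \tag{2.1}$$
for smooth convex increasing $\lambda$. Where $\operatorname{tr}_qf>0$, the form $Lf$ has at least $n-q+1$ positive eigenvalues.

**Siegel coordinates.** Put
$$z=\frac{(x_1,\dots,x_{n-1})}{1-x_n},\qquad w=\frac{1+x_n}{1-x_n},\qquad v=\operatorname{Im}w,\qquad t=\operatorname{Re}w-|z|^2=P(x,e_n).$$
Then $X=\{t>0\}$, and the metric is
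$$L(-\log t)=\frac1t\Big(|dz|^2+\frac{|\partial t|^2}{t}\Big). \tag{2.2}$$
The function $-\frac12\log t$ is a Busemann function at $e_n$. The distance $d$ between $(z,v,t)$ and $(z',v',t')$ satisfies
$$4tt'\cosh^2d=(t+t'+|z-z'|^2)^2+(v-v'-2\operatorname{Im}\langle z,z'\rangle)^2. \tag{2.3}$$
The automorphisms preserving $t$ are the maps
$$(z,w)\mapsto\big(Uz+a,\ w+2\langle Uz,a\rangle+|a|^2+ib\big), \tag{2.4}$$
with $U\in\mathrm U(n-1)$, $a\in\mathbb C^{n-1}$ and $b\in\mathbb R$. Those with $U=1$ and $a=0$ are called *vertical translations*.

**The thin part.** A nontrivial discrete torsion-free group is *parabolic* if it is conjugate to a group of maps (2.4). Such groups are virtually nilpotent [B1]. A subgroup of $\Gamma$ is *elementary* if it is trivial, parabolic, or generated by one loxodromic element. Subgroups of elementary groups are elementary.

Fix $\varepsilon>0$ smaller than the Margulis constant. Put $d_\gamma(x)=d(x,\gamma x)$ and
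$$\mathcal T=\{x\in X:d_\gamma(x)<\varepsilon\text{ for some }\gamma\in\Gamma\setminus\{1\}\}.$$
By the Margulis lemma, the stabilizer in $\Gamma$ of each component of the open set $\mathcal T$ is elementary [B2, §3.5].

## 3. A weighted Poincaré series

Fix $s_*>\delta_\infty(\Gamma)$. Choose a nonempty compact $K$ with $\delta(\Gamma_K)<s_*$, a point $o\in K$, and $R$ with $K\subset\overline B(o,R)$. Put
$$O=\Gamma o,\qquad |g|=d(o,go),\qquad \varrho(x)=d(x,O),$$
$$J(x,y)=\#\{p\in O:d(p,[x,y])\le R\}.$$
The orbit $O$ is uniformly separated, and $\varrho$ descends to a proper function on $M$.

**Lemma 3.1.** *There is $\Lambda\ge0$ such that $\sum_{g\in\Gamma}e^{-s_*|g|-\Lambda J(o,go)}<\infty$.*

If $s_*>\delta(\Gamma)$, we always take $\Lambda=0$. The weight $I$ defined below, and all error terms it causes, then vanish. This case suffices for Theorem A.

*Proof.* Let $\alpha:[0,\ell]\to X$ be the unit-speed segment from $o$ to $go$. It meets finitely many translates $\gamma K$. For each of them, let $e(\gamma)$ be the last time at which $\alpha$ lies in $\gamma K$.

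Start with $\gamma_0=1$, and continue as follows until $\gamma_k=g$.

- If $e(\gamma_i)<\ell$, let $a_{i+1}=\inf\{\tau>e(\gamma_i):\alpha(\tau)\in\Gamma K\}$. Choose $\gamma_{i+1}$ so that this infimum is unchanged when $\Gamma K$ is replaced by $\gamma_{i+1}K$. Then $\alpha(a_{i+1})\in\gamma_{i+1}K$ and $e(\gamma_{i+1})>e(\gamma_i)$.
- If $e(\gamma_i)=\ell$ and $\gamma_i\ne g$, put $\gamma_{i+1}=g$ and $a_{i+1}=\ell$.

The $\gamma_i$ are distinct, so the process ends and $J(o,go)\ge k$. The segment $\alpha([e(\gamma_{i-1}),a_i])$ meets $\Gamma K$ only at its endpoints. Hence $g_i=\gamma_{i-1}^{-1}\gamma_i$ lies in $\Gamma_K$. These segments have disjoint interiors, so $\sum|g_i|\le|g|+2Rk$.

Since $g=g_1\cdots g_k$, the series in the lemma is at most
$$\sum_{k\ge0}\Big(e^{2Rs_*-\Lambda}\sum_{h\in\Gamma_K}e^{-s_*|h|}\Big)^k.$$
This is finite for large $\Lambda$. ∎

We now replace $\Lambda J$ by a smooth function. Choose a smooth $\chi:\mathbb R\to[0,\Lambda]$ that vanishes near $-\infty$ and equals $\Lambda$ on $[-2R-\log2,\infty)$. Set
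$$I(x,y)=\sum_{p\in O}\chi(\log r_p(x,y)).$$
By (G1), the sum is locally finite and $I\ge\Lambda J$. Also $I(\gamma x,\gamma y)=I(x,y)$ for $\gamma\in\Gamma$.

**Lemma 3.2.** *There is $C$ such that $|\nabla_xI(x,y)|+\|L_xI(x,y)\|\le Ce^{-\varrho(x)}$ for all $x,y\in X$.*

*Proof.* Recentre at $x$. The function
$$f_p(x')=\log r_p(x',y)=\log|1-\langle x',y\rangle|-\log|1-\langle x',p\rangle|+\text{const}$$
is pluriharmonic in $x'$, and its gradient at $0$ is $p-y$. Moreover,
$$|p-y|^2\le2|1-\langle p,y\rangle|=2r_x(p,y)=\frac{2}{r_p(x,y)\,c(x,p)^2}.$$
Only points $p$ with $r_p(x,y)\ge\theta_0$ contribute, where $\theta_0>0$ depends on $\chi$. For these points, the gradient and the Levi form of $\chi\circ f_p$ at $x$ are $O(e^{-d(x,p)})$.

By (G1) and (G2), the number of contributing $p$ with $k\le d(x,p)<k+1$ is bounded independently of $x$, $y$ and $k$. All of them satisfy $d(x,p)\ge\varrho(x)$. Summing over $k$ proves the lemma. ∎

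For $s>s_*$ define the positive $\Gamma$-invariant function
$$u_s(x)=\sum_{y\in O}c(x,y)^{-s}e^{-I(x,y)}.$$
This function is smooth. Indeed, let $x$ range over a compact set. By Lemma 3.2, the term for $y=go$ is $O(e^{-s|g|-\Lambda J(o,go)})$. Each derivative of positive order of $\log c(\cdot,y)$ is bounded uniformly in $y\in X$, and $I(\cdot,go)$ has $O(1+|g|)$ nonzero summands. Termwise differentiation therefore costs only a power of $1+|g|$. Since $s>s_*$, Lemma 3.1 gives uniform convergence of all differentiated series.

Let $\nu_x$ be the probability measure on $O$ that gives $y$ the mass $c(x,y)^{-s}e^{-I(x,y)}/u_s(x)$. After recentring at $x$,
$$\frac{u_s(x')}{u_s(0)}=\int P(x',y)^{s/2}\,e^{I(0,y)-I(x',y)}\,d\nu_x(y). \tag{3.1}$$
In these coordinates put $m_s(x)=\int y\,d\nu_x(y)\in T_xX$. Then $|m_s|\le1$.

At $0$, the function $\log P(\cdot,y)$ has gradient $2y$, $(1,0)$-differential $\zeta\mapsto\langle\zeta,y\rangle$, and Levi form $-|\zeta|^2$. By Lemma 3.2,
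$$|\nabla\log u_s-s\,m_s|\le Ce^{-\varrho}. \tag{3.2}$$
Likewise, the Levi form at $0$ of the integrand in (3.1) is
$$-\tfrac s2|\zeta|^2+\tfrac{s^2}4|\langle\zeta,y\rangle|^2+O(e^{-\varrho(x)})|\zeta|^2.$$
Taking traces on $q$-planes gives
$$\operatorname{tr}_q(-u_s)\ge\Big(\tfrac s2\big(q-\tfrac s2\big)-C_se^{-\varrho}\Big)u_s, \tag{3.3}$$
with $C_s=0$ when $\Lambda=0$.

## 4. High superlevel sets have elementary stabilizers

Fix $s>s_*$, and write $u=u_s$ and $m=m_s$. We first show that $\log u$ has almost maximal slope at thick points where $u$ is large.

**Lemma 4.1.** *If $x_j\notin\mathcal T$ and $u(x_j)\to\infty$, then $\varrho(x_j)\to\infty$ and $|m(x_j)|\to1$.*

*Proof.* The first assertion holds because $u$ is bounded on compact subsets of $M$.

Let $x\notin\mathcal T$ and $\theta>0$. Recentring at $x$, we have
$$1-|m(x)|^2=\iint\big(1-\operatorname{Re}\langle y,y'\rangle\big)\,d\nu_x\,d\nu_x\le\iint r_x(y,y')\,d\nu_x\,d\nu_x.$$
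The right side is at most $\theta+2(\nu_x\otimes\nu_x)\{r_x\ge\theta\}$.

Consider a pair $(y,y')$ with $r_x(y,y')\ge\theta$. By (G1), some $x'\in[y,y']$ lies within $R(\theta)$ of $x$. Using $I\ge\Lambda J$ and Lemma 3.2, we get
$$\Lambda J(y,y')\le\Lambda J(x',y)+\Lambda J(x',y')\le I(x,y)+I(x,y')+C_\theta.$$
Also $c(x,y)c(x,y')\ge\frac14e^{d(y,y')}$. Writing $(y,y')=(\gamma o,\gamma go)$, we see that the mass of this pair is at most
$$C'_\theta\,u(x)^{-2}\,e^{-s|g|-\Lambda J(o,go)}.$$

For fixed $g$, each $\gamma$ that occurs satisfies $d(\gamma^{-1}x,[o,go])\le R(\theta)$. The orbit $\Gamma x$ is $\varepsilon$-separated because $x\notin\mathcal T$. By (G2), there are $O_\theta(1+|g|)$ such $\gamma$. Therefore
$$1-|m(x)|^2\le\theta+\frac{C''_\theta}{u(x)^2}\sum_{g\in\Gamma}(1+|g|)\,e^{-s|g|-\Lambda J(o,go)},$$
with $C''_\theta$ independent of $x$. The series converges by Lemma 3.1. Put $x=x_j$, let $j\to\infty$, and then let $\theta\to0$. ∎

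Next we show that, where $u$ is large, its gradient points into the thin part.

**Lemma 4.2.** *There is $A_0$ with the following property. If $x\notin\mathcal T$, $u(x)>A_0$, and $\gamma\in\Gamma$ satisfies $d_\gamma(x)=\varepsilon$, then the derivative of $d_\gamma$ along $\nabla\log u$ at $x$ is negative.*

*Proof.* Otherwise there are $x_j\notin\mathcal T$ and $\gamma_j\in\Gamma$ with $u(x_j)\to\infty$, $d_{\gamma_j}(x_j)=\varepsilon$, and nonnegative derivative.

Recentre at $x_j$. Then $u/u(x_j)$ becomes a function $F_j$, and $\gamma_j$ becomes an automorphism $g_j$ with $F_j\circ g_j=F_j$ and $d(0,g_j0)=\varepsilon$. Pass to a subsequence along which $g_j\to g$ in $\mathrm{PU}(n,1)$ and the recentred measures $\nu_{x_j}$ converge weakly on $\overline X$.

By Lemma 4.1, the barycentre of the limit measure has norm $1$. The limit is therefore the Dirac mass at a boundary point, which we may take to be $e_n$.

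Since $\varrho(x_j)\to\infty$, Lemma 3.2 shows that the exponential factor in (3.1) tends to $1$, uniformly in $y$ and locally uniformly in $x'$. Hence
$$F_j\longrightarrow P(\cdot,e_n)^{s/2}=t^{s/2}$$
locally uniformly. It follows that $g$ preserves $t$, so it has the form (2.4). Here $(a,b)\ne(0,0)$, because $d(0,g0)=\varepsilon$.

By (3.2), $\nabla\log F_j(0)\to se_n$. The distance function is smooth off the diagonal. Passing to the limit, the derivative of $d_g$ at $0$ in the direction $e_n$ is nonnegative.

This direction is that of increasing $t$ on the line $z=0$, $v=0$. On that line, (2.3) gives
$$\cosh^2d_g=\Big(1+\frac{|a|^2}{2t}\Big)^2+\Big(\frac b{2t}\Big)^2.$$
The derivative of this expression in $t$ is strictly negative, a contradiction. ∎

**Proposition 4.3.** *For sufficiently large $A$, the stabilizer in $\Gamma$ of every component of $\{u>A\}\subset X$ is elementary. If $\mathcal T=\emptyset$, then $u$ is bounded.*

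*Proof.* Choose $s_*<s_0<s_1<s_2<s$. By (3.2), Lemma 4.1, and the boundedness of $u$ on compact subsets of $M$, every sufficiently large $A\ge A_0$ satisfies
$$|\nabla\log u_{s_0}|\le s_1\ \text{ on }\{u>A\},\qquad |\nabla\log u|\ge s_2\ \text{ on }\{u>A\}\setminus\mathcal T. \tag{4.1}$$
The vector field $\nabla\log u$ is smooth, bounded and $\Gamma$-invariant. Its flow is therefore complete and commutes with $\Gamma$. Let $x(\tau)$, $\tau\ge0$, be a trajectory starting in $\{u>A\}$. It stays in that set.

*Step 1: the trajectory enters $\mathcal T$.* Suppose not. By (4.1), its length $\ell(\tau)$ up to time $\tau$ tends to infinity. Since $u\le u_{s_0}$, the same estimates give
$$\log u(x(0))+s_2\ell(\tau)\le\log u(x(\tau))\le\log u_{s_0}(x(\tau))\le\log u_{s_0}(x(0))+s_1\ell(\tau).$$
This contradicts $s_1<s_2$. In particular, $\{u>A\}$ is empty if $\mathcal T$ is empty.

*Step 2: once in $\mathcal T$, the trajectory stays there.* Otherwise let $\tau_1$ be the first subsequent time with $x(\tau_1)\notin\mathcal T$. By proper discontinuity, there is a single $\gamma\ne1$ with $d_\gamma(x(\tau))<\varepsilon$ along a sequence of times $\tau\uparrow\tau_1$. Then $d_\gamma(x(\tau_1))=\varepsilon$, and the derivative of $d_\gamma(x(\tau))$ at $\tau_1$ is nonnegative. This contradicts Lemma 4.2.

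*Step 3: conclusion.* Assign to each point of $\{u>A\}$ the component of $\mathcal T$ in which its trajectory eventually stays. This assignment is $\Gamma$-equivariant. It is locally constant, by Step 2, the openness of the components of $\mathcal T$, and the continuity of the flow.

The assignment is thus constant on each component $W$ of $\{u>A\}$. The stabilizer of $W$ consequently preserves a component of $\mathcal T$, and so it is elementary. ∎

## 5. Elementary groups

The parabolic groups with Stein quotient were determined in [Mi, S]. Here we construct explicit exhaustions for every $q$. We begin with a standard normal form.

**Lemma 5.1.** *After conjugation, a discrete parabolic group $H$ has a finite-index subgroup $H_0$ with the following property. There is a complex subspace $F\subset\mathbb C^{n-1}$ such that, in the notation (2.4), the linear parts $U$ of the elements of $H_0$ commute and fix $F$ pointwise, and their translation parts $a$ lie in $F$.*

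*The orbits of $H$ in $\mathbb C^{n-1}$ are at finite Hausdorff distance from the real span $V$ of these translation parts.*

*Proof.* Take a nilpotent subgroup of finite index. The closure of its group of linear parts is a compact nilpotent Lie group, whose identity component is a torus $\mathbb T$. Passing to a further finite-index subgroup $H_0$, we may assume that the linear parts form a dense subgroup of $\mathbb T$.

Let $F$ be the fixed space of $\mathbb T$. The affine action of $H_0$ splits over $F\oplus F^\perp$. By density, some $h_0\in H_0$ has a linear part $U_0$ without eigenvalue $1$ on $F^\perp$.

A commutator in $H_0$ acts on $F^\perp$ as translation by some vector $a'$. Its iterated commutators with $h_0$ translate by $(U_0-1)^ja'$. Nilpotency forces $a'=0$. So the action on $F^\perp$ is abelian, and it fixes the unique fixed point of $h_0$. Conjugate by a map (2.4) to move that point to $0$. This proves the first assertion.

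The $H_0$-orbit of $0$ is now a subgroup of $V$ that spans $V$, so it is cocompact in $V$. Any two $H_0$-orbits are at finite Hausdorff distance, and each $H$-orbit is a finite union of them. ∎

We keep this notation for the rest of the section. By (2.4), the commutator of two elements of $H_0$ with translation parts $a,a'$ is the vertical translation by $\pm4\operatorname{Im}\langle a,a'\rangle$. Hence:

**(V)** If $\operatorname{Im}\langle\cdot,\cdot\rangle$ does not vanish identically on $V$, then $H_0$ contains a nontrivial vertical translation. This applies whenever $\kappa(H)\ge1$.

**Proposition 5.2.** *Let $H$ be elementary and $1\le q\le n$. If $H$ is parabolic, assume that $\kappa(H)<q$. Then $X/H$ has a smooth exhaustion $\psi\ge0$ with $\operatorname{tr}_q\psi\ge0$.*

*Proof.* If $H$ is trivial or loxodromic, take the squared distance to a point or to the axis. This function is smooth and convex, hence plurisubharmonic, and it exhausts $X/H$.

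Let $H$ be parabolic, and put $\kappa=\kappa(H)$. It suffices to construct $\psi$ for $H_0$, since we can then sum $\psi\circ h$ over the cosets $H_0h$. The functions $t$ and $D(z)=\operatorname{dist}(z,V)^2$ are $H_0$-invariant.

*Step 1: a function controlling $t$ and $D$.* For a tangent vector with $z$-component $\zeta$, write $\zeta=\zeta'+\zeta''$ with $\zeta'\in V\cap iV$ and $\zeta''\perp V\cap iV$. Since $D$ is a nonnegative real quadratic form,
$$LD(\zeta)=\tfrac12\big(D(\zeta)+D(i\zeta)\big),\qquad |\partial D|^2\le2D\cdot LD.$$
The inequality follows from Cauchy–Schwarz. The kernel of $LD$ on $\mathbb C^{n-1}$ is $V\cap iV$. A large constant multiple $E$ of $D$ therefore satisfies
$$LE\ge(2n+2)|\zeta''|^2,\qquad |\partial E|^2\le2E\cdot LE.$$

Put $\phi=t+E$ and $N=4n+1$. Note that $Lt=-|\zeta|^2$. On $\{8nE\le t\}$ we have $\phi\le2t$, so
$$\begin{aligned}
\frac{L(\phi^N)}{N\phi^{N-1}}&=LE-|\zeta|^2+\frac{4n}{\phi}|\partial t+\partial E|^2\\
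&\ge LE-|\zeta|^2+\frac{2n}t\Big(\frac12|\partial t|^2-|\partial E|^2\Big)\\
&\ge\frac12LE-|\zeta|^2+\frac nt|\partial t|^2\\
&\ge-|\zeta'|^2+n\Big(|\zeta''|^2+\frac{|\partial t|^2}t\Big).
\end{aligned}$$
By (2.2), the last form has the eigenvalue $-t$ with multiplicity $\kappa$, and its other eigenvalues equal $nt$. Since $-\kappa+n(q-\kappa)>0$, we get $\operatorname{tr}_q(\phi^N)>0$ on $\{8nE\le t\}$.

The function $B=((8n+1)E)^N$ is plurisubharmonic on $X$. Choose a smooth convex $\beta$ with $\beta(\tau)=0$ for $\tau\le0$ and $\beta(\tau)=\tau-1$ for $\tau\ge2$. Set
$$\Psi=B+\beta(\phi^N-B).$$
Then $0\le\beta'\le1$ and
$$L\Psi\ge(1-\beta')LB+\beta'L(\phi^N).$$
The factor $\beta'$ is nonzero only where $\phi^N>B$, that is, where $8nE<t$. Thus $\operatorname{tr}_q\Psi\ge0$ everywhere. Also $\Psi\ge\max(0,\phi^N-1)$, so $t$ and $D$ are bounded above on each sublevel set of $\Psi$.

*Step 2: a function controlling $v$.* We find a smooth $H_0$-invariant plurisubharmonic function $G\ge0$ such that every set
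$$\{D\le T,\ G\le T,\ T^{-1}\le t\le T\} \tag{5.1}$$
is compact modulo $H_0$.

If $H_0$ contains a nontrivial vertical translation, take $G=0$. Indeed, we can first use $H_0$ to move $z$ into a bounded set, and then use the vertical translation to bound $v$.

Otherwise, by (V), a unitary change of coordinates makes $V=\mathbb R^l\times\{0\}$. Consider the map
$$\pi=\Big(\operatorname{Re}z_1,\dots,\operatorname{Re}z_l,\ \operatorname{Im}\big(w-\textstyle\sum_{j\le l}z_j^2\big)\Big):X\to\mathbb R^{l+1}.$$
Its components are pluriharmonic. By (2.4), $\pi\circ h=\pi+(a,b)$ for $h\in H_0$. The vectors $(a,b)$ form a cocompact subgroup of their real span $S$.

Take $G=\operatorname{dist}(\pi,S)^2$. It is invariant, and it is a sum of squares of pluriharmonic functions. The map $(\pi,D,\log t)$ is proper on $X$, so (5.1) is compact modulo $H_0$.

Finally, $1/t=\exp(-\log t)$ is plurisubharmonic. The function $\psi=\Psi+G+1/t$ has all the required properties. ∎

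**Lemma 5.3.** *Suppose that $\Gamma$ has a parabolic subgroup $H$ with $\kappa(H)\ge q\ge1$. Then:*

*(a) $\delta_\infty(\Gamma)\ge q+1$;*

*(b) $M$ is neither $q$-convex nor holomorphically convex.*

*Proof.* By (V), there is a nontrivial vertical translation $\sigma\in H_0$. By (2.3), $d_\sigma$ depends only on $t$ and tends to $0$ as $t\to\infty$.

(a) Put $l=\dim_{\mathbb R}V\ge2q$. Choose $h_1,\dots,h_l\in H_0$ whose translation parts form a basis of $V$. For $T\ge1$, the elements
$$h_1^{j_1}\cdots h_l^{j_l}\sigma^j,\qquad |j_i|\le T,\quad |j|\le T^2,$$
are distinct. They send $(0,0,1)$ to points $(z,v,1)$ with $|z|=O(T)$ and $|v|=O(T^2)$. By (2.3), these points lie within distance $2\log T+O(1)$ of $(0,0,1)$. Hence
$$\delta(H_0)\ge(l+2)/2\ge q+1.$$

It remains to show that $\delta_\infty(\Gamma)\ge\delta(H_0)$. Take any $s_*>\delta_\infty(\Gamma)$ and use the notation of Section 3. Since $O$ is uniformly separated and $\sigma$-invariant, $t$ is bounded above on $O$.

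Let $h\in H_0$. Triangles with an ideal vertex are uniformly thin. So each point counted by $J(o,ho)$ lies within a bounded distance of one of the rays from $o$ and $ho$ to $e_n$. The $1$-Lipschitz function $\frac12\log t$ increases at unit speed along both rays, from the same initial value. Each counted point is therefore within a bounded distance of $o$ or $ho$.

Thus $J(o,ho)$ is bounded on $H_0$, and Lemma 3.1 gives $s_*\ge\delta(H_0)$.

(b) Choose a complex $q$-dimensional subspace $Y\subset V\cap iV$. For $T>1$ consider the closed complex $q$-ball
$$\Delta_T=\{(z,w):z\in Y,\ w=T,\ |z|^2\le T-1\}\subset X.$$
Its boundary lies in $\{z\in V,\ t=1\}$, which is compact modulo $H_0$. Its centre leaves every compact subset of $M$ as $T\to\infty$, because $d_\sigma\to0$ there. By the maximum principle, $M$ is not holomorphically convex.

Suppose that an exhaustion $f$ has at least $n-q+1$ positive Levi eigenvalues outside a compact set $Q$. For large $T$, the maximum of $f$ on $\Delta_T$ is attained at an interior point whose image is outside $Q$. At that point $Lf\le0$ on a complex $q$-plane, a contradiction. ∎

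## 6. Proofs of the theorems

*Proof of Theorem C.* Lemma 5.3 proves (3) and the necessity of $(\mathrm P_q)$ in (1) and (2).

Assume $(\mathrm P_q)$, and choose $\delta_\infty(\Gamma)<s_*<s<s'<2q$. In case (2), choose $s_*>\delta(\Gamma)$, so that $\Lambda=0$. We regard invariant functions as functions on $M$.

Put $\varphi=1/u_{s'}>0$. It is a convex increasing function of $-u_{s'}$. By (2.1) and (3.3), there is $\varrho_0\ge0$ such that
$$\operatorname{tr}_q\varphi>0\quad\text{on }\{\varrho\ge\varrho_0\}.$$
In case (2) we take $\varrho_0=0$.

Let $A>0$ be as in Proposition 4.3 for $u_s$, and put $Z=\{u_s\le A+2\}\subset M$. Termwise comparison gives
$$u_{s'}\le(\cosh\varrho)^{-(s'-s)}u_s. \tag{6.1}$$
Hence $Z\cap\{\varphi\le T\}$ is compact for every $T$.

Enumerate the components of $\{u_s>A\}\subset M$ as $\Omega_1,\Omega_2,\dots$. There may be finitely many, or none. Write $\Omega_j=W_j/H_j$, where $W_j$ is a component of $\{u_s>A\}\subset X$ and $H_j$ is its stabilizer. Thus $\Omega_j$ is also an open subset of $X/H_j$.

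Each $H_j$ is elementary by Proposition 4.3. After adding a constant, Proposition 5.2 gives a smooth exhaustion $\psi_j\ge j$ of $X/H_j$ with $\operatorname{tr}_q\psi_j\ge0$.

Choose a smooth $\eta:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,A+1]$ and $1$ on $[A+2,\infty)$. Define
$$\psi=\eta(u_s)\,\psi_j\ \text{ on }\Omega_j,\qquad \psi=0\ \text{ on }\{u_s<A+1\}.$$
These open sets cover $M$, and the definitions agree on overlaps. So $\psi$ is smooth and nonnegative. Moreover, $\operatorname{tr}_q\psi\ge0$ outside $Z$.

The continuous function $|\operatorname{tr}_q\psi|/\operatorname{tr}_q\varphi$ is bounded on each compact set $Z\cap\{\varrho\ge\varrho_0\}\cap\{\varphi\le T\}$. We can therefore choose a smooth convex $\lambda:[0,\infty)\to[0,\infty)$ with $\lambda'\ge1$ and
$$\lambda'(\varphi)\operatorname{tr}_q\varphi>|\operatorname{tr}_q\psi|\quad\text{on }Z\cap\{\varrho\ge\varrho_0\}.$$
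Set
$$\Phi=\lambda(\varphi)+\psi.$$
By (2.1), $\operatorname{tr}_q\Phi>0$ on all of $\{\varrho\ge\varrho_0\}$.

It remains to check that $\Phi$ is an exhaustion. Since $\Phi\ge\varphi+\psi$,
$$\{\Phi\le T\}\subset\big(Z\cap\{\varphi\le T\}\big)\cup\bigcup_{j\le T}\{x\in\Omega_j:u_s(x)\ge A+2,\ \psi_j(x)\le T\}.$$
The first set on the right is compact. The set $W_j\cap\{u_s\ge A+2\}$ is closed in $X$, because $u_s=A$ on $\partial W_j$. Its image in $X/H_j$ is therefore closed, and it meets $\{\psi_j\le T\}$ in a compact set. So each of the finitely many remaining sets is compact as well.

Thus $\Phi$ is an exhaustion, and $M$ is $q$-convex. In case (2) we have $\varrho_0=0$, so $M$ is $q$-complete. ∎

*Proof of Theorems A and B.* Apply Theorem C with $q=1$. In both cases $\delta_\infty(\Gamma)<2$, so $(\mathrm P_1)$ holds. By Grauert's solution of the Levi problem [Gr, N], a $1$-complete manifold is Stein and a $1$-convex manifold is holomorphically convex. ∎

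## 7. Consequences and sharpness

**Corollary 7.1.**

1. *If $\delta_\infty(\Gamma)<\delta(\Gamma)=2$, then $M$ is Stein unless $\Gamma$ is complex Fuchsian.*
2. *If $\delta(\Gamma)<2$ and the injectivity radius of $M$ is bounded away from zero, then $M$ is hyperconvex: it has a negative strictly plurisubharmonic function tending to $0$ at infinity.*
3. *If $\Gamma'<\mathrm{PU}(n,1)$ is discrete and finitely generated, possibly with torsion, and $\delta(\Gamma')<2$, then $X/\Gamma'$ is a Stein space.*

*Proof.* (1) By Theorem B, $M$ is holomorphically convex. If it is not Stein, it contains a compact subvariety of positive dimension. Sarem's theorem quoted in Section 1 then shows that $\Gamma$ is complex Fuchsian.

(2) Choose $\varepsilon$ so small that $\mathcal T=\emptyset$, and take $\delta(\Gamma)<s_*<s<s'<2$. By Proposition 4.3, $u_s$ is bounded. By (3.3) and (6.1), $-u_{s'}$ is the required function.

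(3) By Selberg's lemma, $\Gamma'$ has a torsion-free normal subgroup of finite index. Apply Theorem A to it. The quotient of a Stein manifold by a finite group is a Stein space. ∎

**Sharpness.** A torsion-free cocompact lattice of $\mathrm{SU}(q,1)$, acting on $X$ in the standard way, has $\delta=2q$ and no parabolic subgroups. Its quotient contains a compact complex $q$-manifold, so it is not $q$-complete. Thus the strict inequalities in Theorems A and C(2) cannot be relaxed.

For $q\le n-1$, a lattice in the group of maps (2.4) with $U=1$ and $a\in\mathbb C^q$ has $\kappa=q$ and $\delta=\delta_\infty=q+1$. By Lemma 5.3, its quotient is neither $q$-convex nor holomorphically convex. Thus the strict inequalities in Theorems B and C(3) cannot be relaxed either.
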